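# Expanding Ricci solitons on every vector bundle of rank at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wink constructed two-parameter families of asymptotically conical expanding Ricci solitons on vector bundles associated with the Hopf fibrations. We prove that every real vector bundle of rank at least two, over any manifold, carries a complete non-Einstein gradient expanding Ricci soliton. No symmetry, Einstein or Kähler condition is imposed. Over a closed base the solitons are asymptotically conical, and their links fill an open set of metrics on the sphere bundle. They are strictly stable, and they have positive scalar curvature if the rank is at least three.

## 1. Introduction

An *expander* is a complete Riemannian manifold with a function $u$ such that
$$\operatorname{Ric}+\tfrac12 g=\nabla^2u. \tag{1}$$
It is *asymptotically conical* (AC), with closed link $(Y,\gamma)$, if the complement of a compact set is identified with $(r_0,\infty)\times Y$ so that
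$$|\nabla^j(g-g_\gamma)|=O(r^{-2-j})\quad\text{for all } j\ge 0,\qquad g_\gamma=dr^2+r^2\gamma,$$
with norms and derivatives taken with respect to $g_\gamma$.

We write $S$ for the scalar curvature. For any 2-tensor $h$ put $(\mathring Rh)_{ij}=R_{iljm}h_{lm}$, with the sign for which $\mathring Rg=\operatorname{Ric}$. An expander is *strictly stable* if there is $\beta>0$ such that, for all compactly supported symmetric $h$,
$$\int\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)e^u\ \ge\ \beta\int|h|^2e^u .$$

### Previous results

Wink [W1, Theorem A] found a two-parameter family of cohomogeneity one AC expanders, and a one-parameter family of steady solitons, on each of the following bundles: $CaP^2\setminus\{pt\}$, $\mathbb HP^{m+1}\setminus\{pt\}$, and the twistor $\mathbb R^3$-bundle over $\mathbb HP^m$ for $m\ge3$. The main related existence results for expanders are these.

* Wink [W2] added the cases $m=1,2$, and line bundles over products of Fano Kähler–Einstein manifolds. Chi [Ch] found a three-parameter family on $\mathbb HP^{m+1}\setminus\{pt\}$. Donovan [Do] found three-parameter families in dimension four.
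* Nienhaus and Wink [NW], extending [DW, BDGW], treated trivial bundles over products of Einstein manifolds. Gomes and Marrocos [GM] gave examples on flat bundles.
* Conlon and Deruelle [CD] constructed Kähler expanders on suitable resolutions of Kähler cones, including certain negative holomorphic bundles. These are strictly stable [LT]. A non-Kähler deformation of such an expander appears in [BCC].
* Deruelle [De] constructed expanders on $\mathbb R^n$ coming out of positively curved cones. Bamler and Chen [BC] did so on $\mathbb R^4/\Gamma$ for cones of nonnegative scalar curvature.

To my knowledge, every earlier construction on a bundle over a positive-dimensional base needs special geometry on the base.

### New results

**Theorem 1.** *Let $E$ be a real vector bundle of rank $k\ge2$ over a connected manifold $B$ of dimension $b\ge1$, without boundary. Then $E$ carries a strictly stable, non-Einstein expander of bounded curvature, with $S>0$ if $k\ge3$. If $B$ is closed, $E$ carries an infinite-dimensional family of pairwise non-homothetic AC expanders with these properties.*

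For the precise version, give $E$ a fibre metric and a metric connection $A$, and give $B$ a complete metric $g_B$. Call these data *bounded* if the curvatures of $g_B$ and $A$, and their first four covariant derivatives, are bounded. This is automatic if $B$ is closed.

Let $Y$ be the unit sphere bundle. Let $\gamma^v$ be the round metric on its fibres, extended by zero on horizontal vectors, and put
$$\gamma_{a,\Lambda}=a^2\gamma^v+\Lambda^2g_B .$$

**Theorem 2.** *There is $a_0=a_0(k,b)>0$ with the following property. For all bounded data and all $a\in(0,a_0]$ there is $\epsilon_0>0$ such that, whenever $\Lambda>0$ and a smooth metric $\gamma$ on $Y$ satisfy*
$$\epsilon:=\Lambda^{-1}+\|\gamma-\gamma_{a,\Lambda}\|_{C^3(\gamma_{a,\Lambda})}\le\epsilon_0,$$
*the manifold $E$ carries a non-Einstein expander $(g,u)$ of bounded curvature with these properties.*

* *(a) Outside a disc bundle, $|g-g_\gamma|+|\mathrm{Rm}_g|=O(r^{-2})$. If $B$ is closed, then $g$ is AC with link $(Y,\gamma)$.*
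* *(b) The expander is strictly stable.*
* *(c) If $k\ge3$, then $S>0$.*
* *(d) The pair $(g,u)$ is invariant under every bundle automorphism preserving the data and $\gamma$. For fixed $a$ and $\Lambda$, the map $\gamma\mapsto g$ is continuous from $C^\infty_{loc}$ to $C^2_{loc}$.*

**Corollary 3.**

1. *Let $\mathsf K\subset\mathsf H\subset\mathsf G$ be compact Lie groups, with $\mathsf G/\mathsf H$ connected and of positive dimension. Let $\mathsf H$ act orthogonally on $\mathbb R^k$, $k\ge2$, with unit sphere $\mathsf H/\mathsf K$. Then $\mathsf G\times_{\mathsf H}\mathbb R^k$ carries $\mathsf G$-invariant AC expanders whose links fill a nonempty open set of invariant metrics on $\mathsf G/\mathsf K$. There is no condition on the isotropy representation.*
2. *Every finitely presented group is the fundamental group of a 6-dimensional AC expander, and of a 7-dimensional one with $S>0$.*

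Thus the expanding part of [W1, Theorem A] extends from the Hopf bundles to all bundles of rank at least two over closed manifolds, and from two parameters to infinitely many. The rank condition cannot be dropped (Section 7).

We construct no new steady solitons. Those of [W1] are asymptotic to paraboloids over positive Einstein metrics on $Y$. By Myers' theorem no such metric exists when $\pi_1(B)$ is infinite, so that part of Theorem A has no analogue in this generality.

### Method

When the base is very large, $E$ looks locally like $\mathbb R^k\times\mathbb R^b$, which carries the expanders of [NW]. The main step, Proposition 8, is a scalar barrier for the linearised equation on these models when the cone angle is small.

The use of scalar curvature as a barrier goes back to Anderson and Chow [AC]; see [Ca] for nonnegatively curved warped products. Our models have sectional curvatures of both signs. We handle this by showing that, on a suitable three-dimensional space of tensors, $\mathring R$ has at most one positive eigenvalue up to a small error. The weighted Schauder theory and the strategy for the gradient property follow ideas from [De, BC].

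## 2. The model solitons

The solitons of this section appear in [NW]. We derive the facts we need. Put $\ell=k-1$ and $n=k+b$. On $\mathbb R^k\times\mathbb R^b$ consider
$$g_0=dt^2+f(t)^2g_{S^\ell}+w(t)^2|dz|^2$$
with potential $\phi(t)$. Set
$$x=\dot f/f,\qquad y=\dot w/w,\qquad p=\dot\phi,\qquad \xi=p+\ell x+by .$$
Equation (1) becomes
$$\dot x=-\xi x+\frac{\ell-1}{f^2}+\frac12,\qquad \dot y=-\xi y+\frac12,\qquad \dot\xi=\frac12-\ell x^2-by^2. \tag{2}$$
Write $V=\nabla\phi$ and $\Delta_\phi=\Delta+\nabla_V$. On functions of $t$ we have $\Delta_\phi=\partial_t^2+\xi\partial_t$.

**Lemma 4.** *For each $C\ge2k$ there is a complete smooth solution with $\phi(0)=k\ddot\phi(0)=C$. The values $f(t)$ and $\phi(t)$ depend continuously on $C$. For $t>0$ we have $x,y,p,\dot p>0$ and*
$$\Delta_\phi\phi=\phi,\qquad p^2\le\phi,\qquad px\le\phi,\qquad \xi^2\ge\phi+x^2,\qquad y\le\frac1{2\sqrt C}. \tag{3}$$

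*Proof.* Substitute $x=t^{-1}+tU_1$, $y=tU_2$, $\xi=\ell t^{-1}+tU_3$ and $f^{-2}=t^{-2}+U_4$. This gives
$$\begin{aligned}
t\dot U_1&=-kU_1-U_3+(\ell-1)U_4+\tfrac12-t^2U_1U_3,\\
t\dot U_2&=-kU_2+\tfrac12-t^2U_2U_3,\\
t\dot U_3&=-2\ell U_1-U_3+\tfrac12-t^2(\ell U_1^2+bU_2^2),\\
t\dot U_4&=-2U_1-2U_4-2t^2U_1U_4 .
\end{aligned}$$
At $t=0$ the right side vanishes on the line $U_2=\frac1{2k}$, $U_3=\frac12-2\ell U_1$, $U_4=-U_1$. Its linear part has eigenvalues $0,-3,-k,-k$, none of which is positive. By the Briot–Bouquet theorem, each point of this line is the initial value of a solution that is analytic in $t^2$ and in the initial value.

Then $f$ is odd with $\dot f(0)=1$, and $w,\phi$ are even, so the soliton is smooth at $t=0$. We arrange $k\dot p(0)=C$ by choosing
$$-3\ell U_1(0)=\frac Ck+\frac b{2k}-\frac12 , \tag{4}$$
and we set $\phi(0)=C$.

By Hamilton's identity, $\Delta_\phi\phi-\phi$ is constant. It vanishes at $t=0$, so $\dot p+\xi p=\phi$. Together with (2) this gives
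$$\ddot p+\xi\dot p=p\big(\tfrac12+\ell x^2+by^2\big),\qquad \xi^2=\phi+\ell x^2+by^2+\frac{\ell(\ell-1)}{f^2}+\frac{n-2}2 .$$
Each of $x,y,p,\dot p$ is positive for small $t>0$ and would have positive derivative at its first zero. So all four stay positive. This proves (3), where the last inequality follows from $\dot y\le\frac12-\sqrt C\,y$.

Finally, $0<x,y<\xi$ and $\dot\xi\le\frac12$, and $f$ is increasing. Hence the solution exists for all $t$. ∎

Let $\mathcal O^m$ be the class of smooth functions whose $j$-th derivative is $O(t^{m-j})$ as $t\to\infty$, for every $j$.

**Lemma 5.** *We have $\phi/t^2\to\frac14$. There are a number $a=a(C)>0$ and a solution $r(t)$ of $\dot r=r/(2p)$ with $r/t\to1$ such that, after multiplying $w$ by a constant,*
$$\dot r,\quad \frac f{ar},\quad \frac wr,\quad 2px,\quad 2py\ \in\ 1+\mathcal O^{-2}. \tag{5}$$

*Proof.* Since $p$ increases, $\xi\ge\sqrt\phi\to\infty$. Hence $x,y\to0$ and $\dot\xi\to\frac12$. Comparison with multiples of $t^{-j-1}$ now shows that
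$$\dot v+\xi v=O(t^{-j})\quad\Longrightarrow\quad v=O(t^{-j-1}).$$
Apply this inductively to the $j$-th derivatives of the first two equations in (2). It gives $x,y\in\mathcal O^{-1}$.

Therefore $\xi,p\in\rho/2+\mathcal O^{-1}$, where $\rho=t+\text{const}$. By (2),
$$y=\frac{\frac12-\dot y}{\xi}\in\rho^{-1}+\mathcal O^{-3},\qquad x=\frac{\frac12+(\ell-1)f^{-2}-\dot x}{\xi}\ge\rho^{-1}-O(t^{-3}).$$
So $f$ grows at least linearly and $f^{-2}\in\mathcal O^{-2}$. It follows that $x\in\rho^{-1}+\mathcal O^{-3}$. Also $1/(2p)\in\rho^{-1}+\mathcal O^{-3}$. Integration proves the lemma. ∎

Thus $V=\frac12r\partial_r$. The metric $g_0$ differs from the cone $dr^2+r^2(a^2g_{S^\ell}+|dz|^2)$ by a tensor whose $j$-th derivative is $O(r^{-2-j})$. In particular $g_0$ has bounded geometry, and $|\nabla^j\mathrm{Rm}|=O(\phi^{-1-j/2})$.

The curvature operator of $g_0$ is diagonal in an adapted frame. Put
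$$\kappa=-\ddot f/f,\qquad\sigma=f^{-2}-x^2,\qquad\mu=\ddot w/w,\qquad\nu=xy .$$
The sectional curvatures are as follows.

| Plane | radial–sphere | sphere–sphere | radial–base | sphere–base | base–base |
|---|---|---|---|---|---|
| Curvature | $\kappa$ | $\sigma$ | $-\mu$ | $-\nu$ | $-y^2$ |

By (4), $\kappa(0)=\sigma(0)=-3U_1(0)\ge C/(2k\ell)$. Also $\mu(0)=1/(2k)$. The soliton equation gives
$$\kappa+(\ell-1)\sigma=px+b\nu-\tfrac12,\qquad \mu+\ell\nu+(b-1)y^2+py=\tfrac12. \tag{6}$$
Differentiating and using (2), we find
$$\begin{aligned}
\dot\sigma&=2x(\kappa-\sigma),\\
\dot\kappa&=-(\xi-x)\kappa+x\big((\ell-1)\sigma-by^2\big),\\
\dot\mu&=-(\xi-y)\mu+y\big(\ell x^2+(b-1)y^2\big).
\end{aligned}\tag{7}$$

**Lemma 6.** *We have $\sigma>0$. The function $a(C)$ is continuous, and $a(C)^2\le k/(2C)$.*

*Proof.* Put $F_\pm=f^2+2(\ell\pm1)$. By (2),
$$\Delta_\phi F_--F_-=4\dot f^2,\qquad \Delta_\phi F_+-F_+=4(\dot f^2-1).$$
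For any function $F(t)$,
$$\frac d{dt}\Big[f^\ell w^be^\phi(\phi\dot F-F\dot\phi)\Big]=f^\ell w^be^\phi\,\phi\,(\Delta_\phi F-F).$$
Thus $F_-/\phi$ increases, and $F_+/\phi$ decreases from $2k/C$ as long as $\dot f<1$.

Since $\kappa(0)>0$, we have $\dot f<1$ for small $t>0$. Suppose $\dot f=1$ at a first positive time. At that time $\sigma=0$ and
$$2f=\dot F_+\le pF_+/\phi\le2kp/C .$$
So $px=p/f\ge C/k$, and (6) gives $\kappa>0$. Then $\ddot f<0$, a contradiction.

Hence $\dot f<1$ for all $t>0$, so $\sigma>0$. Moreover,
$$\sup_tF_-/\phi=4a^2=\inf_tF_+/\phi\le2k/C .$$
So $a$ is both lower and upper semicontinuous in $C$. ∎

## 3. A barrier on the model

**Lemma 7.** *Let $0<\delta<1$. If $C$ is large enough in terms of $n$ and $\delta$, then*
$$\kappa\ge-\delta,\qquad y^2\le\delta,\qquad0\le\mu,\nu\le\tfrac12,$$
*and at every point one of the following holds:*

* *(I) $\mu\le\delta$ and $\nu\le\delta$;*
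* *(II) $\kappa\ge1/\delta$ and $(\ell-1)\sigma\le\delta\kappa^2$.*

*Proof.* **Global bounds.** By (7), $\mu>0$. Then (6) gives $\mu,\nu\le\frac12$. The bound on $y$ is in (3).

We claim that $\xi\ge2x$ wherever $\kappa<0$. This is clear if $\ell\ge2$. If $\ell=1$, then $\kappa=(\xi-x)x-\frac12$. So $\kappa<0$ and $\xi<2x$ would give
$$C\le\xi^2-x^2\le3(\xi-x)x<\tfrac32,$$
which is false. By the claim and (7), $\dot\kappa>0$ wherever $\kappa<-b/(4C)$. Hence $\kappa\ge-b/(4C)\ge-\delta$.

It follows that $\dot x=-\kappa-x^2\le1-x^2$, so $x\le\coth t\le1+1/t$.

**The outer region.** Choose $T\ge1$ with
$$\frac3{2T}\le\delta,\qquad \frac12e^{-T/4}+\frac{9\ell}{T^2}\le\frac\delta2 .$$
Take $C\ge T^2$ and put $t_0=T/(2\sqrt C)$. For $t\ge t_0$ we have $x\le3\sqrt C/T$, so $\nu\le\delta$. Since $\xi-y\ge\sqrt C/2$, equation (7) gives
$$\dot\mu\le-\frac{\sqrt C}2\Big(\mu-\frac{9\ell}{T^2}-\frac b{4C^2}\Big)\qquad(t\ge t_0).$$
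For large $C$ this gives $\mu\le\delta$ when $t\ge2t_0$. So (I) holds there.

**The inner region.** Let $t\le2t_0\le1$. By (3), $\sqrt\phi\le\sqrt C+\frac12$. For large $C$ we therefore have $\phi\le2C$ and $p+by\le2\sqrt C$. Also the function
$$c(t)=\kappa(0)e^{-2\sqrt Ct}-1$$
is positive on $[0,2t_0]$ for large $C$. We claim that $\kappa,\sigma>c$ on this interval.

Consider a first time at which the claim fails. If $\sigma=c\le\kappa$, then $\dot\sigma\ge0>\dot c$, which is impossible. If $\kappa=c\le\sigma$, then
$$\dot\kappa=-(p+by)\kappa+(\ell-1)x(\sigma-\kappa)-b\nu y\ \ge\ -2\sqrt C\,c-\frac b{4\sqrt C}\ >\ \dot c,$$
which is also impossible.

Thus $\kappa\ge Ce^{-2T}/(2k\ell)-1$. By (3) and (6), $(\ell-1)\sigma\le2C+b/2$. So (II) holds for large $C$. ∎

For any metric, let $\lambda$ be the pointwise largest eigenvalue of the self-adjoint map $\mathring R$ on **all** 2-tensors. We include skew tensors because they are needed for the gradient property.

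**Proposition 8.** *There are $\theta\in(0,\frac14]$ and $C_0$, depending only on $k$ and $b$, with the following property. For $C\ge C_0$ we have $S\ge-\theta/2$, and the model has smooth positive functions $\psi_0(t)$ and $\psi_1(t)$ with*
$$(\Delta_\phi+2\lambda)\psi_i\le-\tfrac\theta8\psi_i .$$
*They are comparable to $\phi^{-\theta}$ and $\phi^{-1}$ respectively, and $(|\nabla\psi_i|+|\nabla^2\psi_i|)/\psi_i$ is bounded.*

*Proof.* In this proof $N\ge1$ denotes constants depending only on $n$. Apply Lemma 7 with a small $\delta$ to be chosen, and put
$$\Sigma=|\kappa|+(\ell-1)\sigma+\delta .$$
In both cases of the lemma, each of $\mu,\nu,y^2$ is at most $\min(\Sigma,\delta+\delta\Sigma)$. Also
$$S=2\ell\kappa+\ell(\ell-1)\sigma-2b\mu-2\ell b\nu-b(b-1)y^2 .$$
For small $\delta$ it follows that
$$|\mathrm{Rm}|\le N\Sigma,\qquad S\ge\tfrac12\Sigma-N\delta. \tag{8}$$

**Step 1: the second eigenvalue.** Let $\mathcal U$ be the three-dimensional space of tensors that are multiples $h_0,h_1,h_2$ of the metric in the radial, sphere and base directions. It contains $g_0$ and is invariant under $\mathring R$. On $\mathcal U$ we have $|h|^2=h_0^2+\ell h_1^2+bh_2^2$ and
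$$\langle\mathring Rh,h\rangle=2h_0(\ell\kappa h_1-b\mu h_2)+\ell(\ell-1)\sigma h_1^2-2\ell b\nu h_1h_2-b(b-1)y^2h_2^2 .$$
Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues on $\mathcal U$. We claim that $\lambda_2\le b\delta$. By the min–max principle, it suffices to find a plane on which the form is at most $b\delta|h|^2$.

In case (I), take the plane $h_1=0$. There the form is at most $2b\mu|h_0h_2|\le\sqrt b\,\delta|h|^2$.

In case (II), take the plane $\ell\kappa h_1=b\mu h_2$. There the first term vanishes and $h_1h_2\ge0$. So the form is at most
$$\ell(\ell-1)\sigma h_1^2=\frac{(\ell-1)\sigma}{\kappa^2}\cdot\frac{b^2\mu^2}\ell h_2^2\le b\delta|h|^2 .$$

**Step 2: an Anderson–Chow inequality with a small error.** We show that
$$\lambda S\le|\operatorname{Ric}|^2+N\delta\Sigma. \tag{9}$$
For $i\ne j$, we have $(\mathring Rh)_{ij}=-\sec(e_i,e_j)h_{ji}$. On trace-free diagonal tensors in the sphere block or the base block, $\mathring R$ acts by $-\sigma$ or $y^2$ respectively. So every eigenvalue on $\mathcal U^\perp$ is, up to sign, one of the sectional curvatures in the table. Note that $\sigma$ occurs only if $\ell\ge2$.

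Testing with $(1,\pm\ell^{-1/2},0)$ and $(0,1,0)$ gives $\lambda_1\ge|\kappa|$ and $\lambda_1\ge(\ell-1)\sigma$. By Lemma 7, therefore,
$$0\le\lambda_1\le\lambda\le\max(\lambda_1,\delta).$$
If $\lambda\le\delta$, then (9) follows from (8). Otherwise $\lambda=\lambda_1$. Let $c_i$ be the components of $g_0$ in an orthonormal eigenbasis of $\mathcal U$. Since $\mathring Rg_0=\operatorname{Ric}$ and $\sum c_i^2=n$,
$$\lambda_1S-|\operatorname{Ric}|^2=\sum_{i=2}^3c_i^2\lambda_i(\lambda_1-\lambda_i)\le nb\delta\lambda_1\le N\delta\Sigma .$$

**Step 3: the barriers.** We use the standard soliton identities
$$\Delta_\phi S=-S-2|\operatorname{Ric}|^2,\qquad\nabla S=-2\operatorname{Ric}(V).$$
For $0<q\le1$ and $M\ge0$, (3) and $\phi\ge4$ give
$$\Delta_\phi(\phi+M)^{-q}\le-\frac q2\,\frac\phi{\phi+M}\,(\phi+M)^{-q}. \tag{10}$$
Put $\psi_0=(S+\theta)\phi^{-\theta}$. If $S+\theta>0$, then (8), (9) and (10) give
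$$\begin{aligned}
\phi^\theta(\Delta_\phi+2\lambda)\psi_0
&\le-S+2(\lambda S-|\operatorname{Ric}|^2)+2\theta\lambda+4\theta\frac{\operatorname{Ric}(V,V)}\phi-\frac\theta2(S+\theta)\\
&\le-\frac12\Sigma+N(\delta+\theta)\Sigma+N\delta-\frac\theta2(S+\theta).
\end{aligned}$$
Fix one $N$ that works here and in (8). Choose $\theta=1/(4N)$, then a small $\delta\le\theta^2/(8N)$, and then $C_0$ from Lemma 7. With these choices,
$$S\ge-\frac\theta2,\qquad N(\delta+\theta)\le\frac12,\qquad N\delta\le\frac\theta4(S+\theta).$$
Hence $(\Delta_\phi+2\lambda)\psi_0\le-\frac\theta4\psi_0$.

Now fix $C\ge C_0$. The function $S+\theta$ lies between two positive constants and has bounded derivatives. So $\psi_0$ has the stated size and derivative bounds.

Finally put $\psi_1=\psi_0\zeta$, where $\zeta=(\phi+M)^{\theta-1}$. By (10), $\Delta_\phi\zeta\le0$. Also $|\nabla\log\zeta|\le M^{-1/2}$. For large $M$ the cross term $2\langle\nabla\psi_0,\nabla\zeta\rangle$ is at most $\frac\theta8\psi_1$, which proves the claim for $\psi_1$. ∎

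**Lemma 9.** *Suppose $k\ge3$. After increasing $C_0$, we have $\inf\phi S>0$ for each $C\ge C_0$.*

*Proof.* By Lemmas 5 and 6, for large $C$,
$$r^2S\to\ell(\ell-1)a^{-2}-(n-1)(n-2)>0 .$$
The function $v=Se^\phi$ satisfies
$$\Delta v-\langle V,\nabla v\rangle-\big(S+\tfrac n2-1\big)v=-2e^\phi|\operatorname{Ric}|^2\le0 .$$
Here $S+\frac n2-1>0$, since $n\ge4$ and $S\ge-\theta/2$. As $v$ depends only on $t$ and is positive for large $t$, the strong minimum principle gives $v>0$ everywhere. ∎

Set $a_0=a(C_0)$. By Lemma 6, every $a\in(0,a_0]$ equals $a(C)$ for some $C\ge C_0$. We fix this model and the bounded data.

From now on, **$K$ denotes constants that may depend on the model and the data, but not on $\Lambda$ or $\gamma$.** We decrease $\epsilon_0$ finitely many times.

## 4. Approximate solitons on $E$

Let $t$ be the fibre norm on $E$. Then $\phi,r,\psi_i$ and $V=p\,\partial_t$ are defined on $E$. Choose a cutoff $\chi(t)$ that vanishes for $t\le1$ and equals $1$ for $t\ge2$. Define
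$$\bar g=dt^2+f^2\gamma^v+w^2\Lambda^2g_B+\chi r^2(\gamma-\gamma_{a,\Lambda}).$$
The first two terms form a smooth $O(k)$-invariant metric on each fibre, extended by zero on horizontal vectors. So $\bar g$ is smooth across the zero section. For small $\epsilon$ it is a complete metric, and $V=\bar\nabla\phi$. Its error is
$$\mathcal E=-2\operatorname{Ric}(\bar g)+\mathcal L_V\bar g-\bar g .$$

For $o\in B$, parametrise $B$ by $z\mapsto\exp_o(z/\Lambda)$, and trivialise $E$ by radial parallel transport. For large $\Lambda$ this gives a local diffeomorphism
$$\Omega=\mathbb R^k\times\{|z|<1\}\to E,$$
which we call a *chart*, although it need not be injective. It pulls $t$ and $V$ back to those of the model.

**Lemma 10.** *In every chart, $e=\bar g-g_0$ satisfies $|\nabla^je|\le K\epsilon\,\phi^{-j/2}$ for $j\le3$, with respect to $g_0$. Moreover,*
$$|\mathrm{Rm}(\bar g)-\mathrm{Rm}(g_0)|+|\mathcal E|+|\bar\nabla\mathcal E|\le K\epsilon\,\phi^{-1}. \tag{11}$$

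*Proof.* The Jacobi and parallel transport equations bound the pulled-back metric $g_B$ and the connection form in $C^3$ on a ball of fixed radius in $T_oB$, uniformly in $o$. After rescaling, $\Lambda^2g_B-|dz|^2$ and the connection form are therefore $O(\Lambda^{-1})$ in $C^3(\{|z|<1\})$. This proves the lemma on $\{t\le2\}$.

On $\{t\ge2\}$ we have $e=f^2e_1+w^2e_2+r^2e_3$, where
$$e_1=\gamma^v-g_{S^\ell},\qquad e_2=\Lambda^2g_B-|dz|^2,\qquad e_3=\gamma-\gamma_{a,\Lambda}.$$
These tensors do not depend on $t$, and their $C^3$ norms on $S^\ell\times\{|z|<1\}$ are at most $K\epsilon$. By homogeneity, $|\nabla^j(r^2e_i)|\le K\epsilon r^{-j}$ for $j\le3$. With (5) this gives the bounds on $e$. Consequently the curvature difference and its first derivative are at most $K\epsilon\phi^{-1}$.

Since $g_0$ is a soliton,
$$\mathcal E=-2\big(\operatorname{Ric}(\bar g)-\operatorname{Ric}(g_0)\big)+\mathcal L_Ve-e .$$
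Finally,
$$\mathcal L_Ve-e=(2px-1)f^2e_1+(2py-1)w^2e_2 .$$
By (5), this tensor and its derivative are at most $K\epsilon\phi^{-1}$. ∎

## 5. Linear theory

For a metric $g$ and a vector field $X$, put $L_{g,X}=\Delta_g+\nabla_X+2\mathring R_g$. Let $\beta=\theta/16$.

Proposition 8 is stable under small perturbations, because $|\nabla\psi_i|+|\nabla^2\psi_i|\le K\psi_i$ and the model has bounded curvature. Working in the charts, we obtain $\epsilon_1>0$ such that, for small $\epsilon$, the condition
$$\|g-\bar g\|_{C^2(\bar g)}+\sup|X-V|\le\epsilon_1 \tag{12}$$
implies
$$\Delta_g\psi_i+X\psi_i+2\lambda(g)\psi_i\le-\beta\psi_i\qquad(i=0,1). \tag{13}$$

**Lemma 11.** *Assume (12), and let $h$ be any $C^2$ 2-tensor.*

1. *If $h$ is defined on a compact domain and vanishes on its boundary, then $\sup|h|/\psi_1\le\beta^{-1}\sup|L_{g,X}h|/\psi_1$.*
2. *If $L_{g,X}h=0$ on $E$ and $\phi^{1/2}|h|$ is bounded, then $h=0$.*

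*Proof.* Put $v=|h|/\psi_i$. Where $v>0$, Kato's inequality and (13) give
$$\Delta v+Xv+2\langle\nabla\log\psi_i,\nabla v\rangle\ge\beta v-|L_{g,X}h|/\psi_i .$$
For part 1, take $i=1$ and evaluate at a maximum.

For part 2, take $i=0$ and suppose $\sup v>0$. The metric is complete with bounded curvature, so the Omori–Yau principle [Ya] applies to the bounded function $v^2$. It gives a sequence of points along which $v\to\sup v$, $\nabla v\to0$ and $\limsup\Delta v\le0$.

Since $\theta<\frac12$, we have $v\to0$ uniformly as $t\to\infty$. So $t$, and hence $|X|$, is bounded along the sequence. The inequality then gives $\beta\sup v\le0$, a contradiction. ∎

Fix $\alpha\in(0,1)$. For $j=0,2$ define
$$\|h\|_{j,\alpha}=\|\phi h\|_{C^{j,\alpha}(\bar g)},$$
using parallel transport along geodesics of length at most one for the Hölder seminorm. By Lemma 10, uniformly equivalent norms are obtained from $g_0$-normal coordinates on balls of a fixed small radius, centred at the points with $z=0$ in the charts. Write $L=L_{\bar g,V}$.

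**Proposition 12.** *For every symmetric $F$ with $\|F\|_{0,\alpha}<\infty$, there is a unique symmetric $h$ with $\|h\|_{2,\alpha}<\infty$ and $Lh=F$. It satisfies $\|h\|_{2,\alpha}\le K\|F\|_{0,\alpha}$.*

*Proof.* Uniqueness is Lemma 11(2).

On a smooth compact domain, the Dirichlet problem for $L$ has index zero. By Lemma 11(1) it is therefore uniquely solvable. Exhaust $E$ by such domains and use interior elliptic estimates. This gives a solution $h\in C^{2,\alpha}_{loc}$ on $E$ with
$$|h|\le K\phi^{-1}\|F\|_{0,\alpha}.$$

The drift $V$ is unbounded, so we estimate derivatives through a parabolic equation. Write $L=\bar\Delta+\mathcal L_V+\mathcal B$, where
$$\mathcal Bh=2\mathring Rh-\bar\nabla^2\phi\circ h-h\circ\bar\nabla^2\phi,\qquad\bar\nabla^2\phi=\operatorname{Ric}(\bar g)+\tfrac12(\bar g+\mathcal E). \tag{14}$$
The coefficients of $\mathcal B$ are uniformly bounded in $C^1$.

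Let $\varphi_s$, $0\le s\le1$, be the flow of $V$. It preserves each chart, commutes with translations in $z$, and multiplies $r$ by $e^{s/2}$. By Lemma 5, the metrics $\varphi_s^*g_0$ are uniformly equivalent to $g_0$ and have uniformly bounded derivatives. Also $\phi\circ\varphi_s\ge\phi$.

The tensors $h_s=\varphi_{1-s}^*h$ satisfy
$$\partial_sh_s=\Delta_{\varphi_{1-s}^*\bar g}\,h_s+(\varphi_{1-s}^*\mathcal B)h_s-\varphi_{1-s}^*F .$$
On each of the coordinate balls $D$ above, this is a uniformly parabolic system with scalar principal part. Its coefficients are continuous, and they are bounded in $C^\alpha(D)$ uniformly in $s$.

We use the interior Schauder estimate that requires Hölder continuity in the space variables only [Br, Kn]. It applies componentwise, with the lower-order coupling absorbed by interpolation. On the concentric ball $D'$ of half the radius it gives
$$\|h_1\|_{C^{2,\alpha}(D')}\le K\sup_{0\le s\le1}\Big(\|h_s\|_{C^0(D)}+\|\varphi_{1-s}^*F\|_{C^\alpha(D)}\Big).$$
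The right side is at most $K\|F\|_{0,\alpha}\sup_D\phi^{-1}$. Since $h_1=h$, the proposition follows. ∎

## 6. Proof of Theorem 2

### Solving the soliton equation

For $g=\bar g+h$, let $W^i=g^{lm}\big(\Gamma(g)^i_{lm}-\Gamma(\bar g)^i_{lm}\big)$ be the DeTurck field. We solve
$$-2\operatorname{Ric}(g)+\mathcal L_{V+W}\,g-g=0. \tag{15}$$
The standard expansion [Sh, Lemma 2.1] reads
$$-2\operatorname{Ric}(g)+\mathcal L_Wg=-2\overline{\operatorname{Ric}}+\bar\Delta h+2\mathring Rh-\overline{\operatorname{Ric}}\circ h-h\circ\overline{\operatorname{Ric}}+Q(h),$$
where the curvatures on the right are those of $\bar g$, and
$$Q(h)=g^{-1}*h*\bar\nabla^2h+g^{-1}*g^{-1}*\bar\nabla h*\bar\nabla h+g^{-1}*\overline{\mathrm{Rm}}*h*h .$$
The term $\mathcal L_Vg$ is linear in $g$. By (14), equation (15) is therefore equivalent to
$$Lh=-\mathcal E-\mathcal N(h),\qquad\mathcal N(h)=\tfrac12(\mathcal E\circ h+h\circ\mathcal E)+Q(h).$$
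The unbounded field $V$ enters $\mathcal N$ only through $\mathcal E$. By (11), $\|\mathcal E\|_{0,\alpha}\le K\epsilon$. For small $h$ and $h'$,
$$\|\mathcal N(h)-\mathcal N(h')\|_{0,\alpha}\le K\big(\epsilon+\|h\|_{2,\alpha}+\|h'\|_{2,\alpha}\big)\|h-h'\|_{2,\alpha}.$$
By Proposition 12, for small $\epsilon_0$ the map $h\mapsto-L^{-1}(\mathcal E+\mathcal N(h))$ is a contraction of a closed ball of fixed small radius. Its fixed point satisfies
$$\|h\|_{2,\alpha}\le K\epsilon. \tag{16}$$
It is smooth by elliptic regularity. The metric $g$ is complete and has bounded curvature. With $X=V+W$, condition (12) holds, and
$$\mathcal L_Xg=2\operatorname{Ric}+g. \tag{17}$$

### The soliton is gradient

All operators in this step belong to $g$. Put $\eta=g(X,\cdot)$ and $\omega=d\eta$, and let $\Delta_H=-(dd^*+d^*d)$.

The trace and divergence of (17), together with the Bianchi identity, give $\Delta\eta+\operatorname{Ric}(X)=0$. Hence
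$$\Delta_H\eta=-2\operatorname{Ric}(X)=\eta-(\mathcal L_Xg)(X,\cdot)=\eta-\mathcal L_X\eta. \tag{18}$$
Applying $d$ gives $\Delta_H\omega+\mathcal L_X\omega=\omega$. The Weitzenböck formula is
$$\Delta_H\omega=\Delta\omega+2\mathring R\omega-\operatorname{Ric}\circ\,\omega-\omega\circ\operatorname{Ric}.$$
Since $\nabla\eta=\operatorname{Ric}+\frac12g+\frac12\omega$, we also have
$$\mathcal L_X\omega=\nabla_X\omega+\operatorname{Ric}\circ\,\omega+\omega\circ\operatorname{Ric}+\omega;$$
the two terms quadratic in $\omega$ cancel by skew symmetry. Adding these formulas gives $L_{g,X}\omega=0$.

Now $\eta=d\phi+h(V,\cdot)+g(W,\cdot)$. We have $|V|\le\phi^{1/2}$, and $\bar\nabla V$ is bounded. So (16) gives $|\omega|\le K\phi^{-1/2}$. By Lemma 11(2), $\omega=0$.

With $d\eta=0$, equation (18) becomes $\eta=d(\operatorname{div}X+|X|^2)$. Thus $X=\nabla u$ for the globally defined function $u=\operatorname{div}X+|X|^2$, and $(g,u)$ is an expander.

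### Curvature, stability and symmetry

By (11) and (16), in each chart,
$$|\mathrm{Rm}(g)-\mathrm{Rm}(g_0)|+|S(g)-S(g_0)|\le K\epsilon\phi^{-1}.$$
Together with Lemma 9, this proves (c). Together with (5) and (16), it proves the first part of (a).

Along the zero section $S(g_0)=C-n/2$, which we may assume positive. On the other hand $S(g)\to0$ as $t\to\infty$. So $g$ is not Einstein.

For (b), let $H$ be a compactly supported symmetric tensor. Multiply (13), with $i=0$, by $|H|^2e^u/\psi_0$ and integrate by parts. This gives
$$\int(2\lambda+\beta)|H|^2e^u\le\int\big|\nabla|H|\big|^2e^u\le\int|\nabla H|^2e^u,$$
which implies strict stability.

For (d), an automorphism preserving the data and $\gamma$ preserves $\bar g$, $\phi$ and the contraction. So it preserves the fixed point $h$, and hence $g$ and $u$.

If $\gamma_i\to\gamma$, then by (16) every subsequence of the corresponding $h_i$ has a further subsequence converging in $C^2_{loc}$. The limit is a solution of (15) for $\gamma$ that satisfies (16). It must be the fixed point, which proves continuity.

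### Asymptotics of all derivatives

Assume $B$ is closed. The constants in this step may depend on $\Lambda$ and $\gamma$. Let $D_\tau$ be the dilation $r\mapsto r/\sqrt\tau$. On $[\frac12,4]\times Y$ and for small $\tau>0$, put
$$g(\tau)=\tau D_\tau^*g,\qquad\bar g(\tau)=\tau D_\tau^*\bar g .$$
By (5), $|\nabla^j(\bar g-g_\gamma)|=O(r^{-2-j})$ for all $j$. So all spatial derivatives of $\bar g(\tau)$ are bounded and Lipschitz in $\tau$ up to $\tau=0$, with $\bar g(0)=g_\gamma$. By (16),
$$|\nabla^j(g(\tau)-\bar g(\tau))|=O(\tau^{1-j/2})\qquad(j\le2).$$

Since $V=\frac12r\partial_r$, equation (15) says that $g(\tau)$ solves the Ricci–DeTurck flow with background $\bar g(\tau)$. In coordinates,
$$\partial_\tau g_{ij}=g^{lm}\partial_l\partial_mg_{ij}+\mathcal F_{ij}(g,\partial g,\bar\Gamma,\partial\bar\Gamma),$$
where $\mathcal F$ is smooth. Thus $\partial^2g$ and $\partial_\tau g$ are bounded. By interpolation, $g$ and $\partial g$ are parabolically Hölder continuous up to $\tau=0$. The initial value is the smooth metric $g_\gamma$.

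Apply local Schauder theory up to the initial time [LSU, Chapter IV] to this equation, and then successively to its spatial derivatives. This bounds all spatial derivatives of $g(\tau)$ on $[1,2]\times Y$, uniformly in $\tau$. The equation then bounds all spatial derivatives of $\partial_\tau g$. Hence $|\nabla^j(g(\tau)-g_\gamma)|=O(\tau)$ for every $j$.

Scaling back gives $|\nabla^j(g-g_\gamma)|=O(r^{-2-j})$. This completes the proof of Theorem 2. ∎

## 7. Consequences

**Proof of Theorem 1.** We first show that bounded data always exist. Choose any fibre metric, metric connection and complete metric $g_B$. For a smooth function $0<v\le1$, the metric $v^{-2}g_B$ is complete.

By the conformal change formulas, the new norms of both curvatures and of their first four derivatives are bounded by a polynomial in $v,|\nabla v|,\dots,|\nabla^6v|$. This polynomial has locally bounded coefficients and no constant term. Take $v=\sum c_i\chi_i$, where $(\chi_i)$ is a locally finite partition of unity with compact supports. If the numbers $c_i>0$ are small enough, the polynomial is at most one everywhere. Theorem 2 now gives the first assertion.

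If $B$ is closed, Theorem 2 realises a nonempty $C^3$-open set of smooth metrics on $Y$ as links. The pointed tangent cone at infinity of an AC metric is the cone over its link, and it is unchanged by homotheties. So non-isometric links give non-homothetic expanders. Since $\dim Y\ge2$, an open set of metrics on $Y$ contains an infinite-dimensional family of isometry classes. ∎

**Proof of Corollary 3.** For part 1, choose $\mathsf G$-invariant data by averaging. Then $Y=\mathsf G/\mathsf K$, and Theorem 2(d) applies to every invariant $\gamma$ near $\gamma_{a,\Lambda}$.

For part 2, take a closed 4-manifold $B$ with the given fundamental group, and use $B\times\mathbb R^2$ and $B\times\mathbb R^3$. ∎

**The rank condition.** The AC statement fails in rank one, already for $B=S^1$. On a two-dimensional AC expander, $\nabla^2u=\frac12(S+1)g$ and $S\to0$ at infinity. So $u$ is proper and has a minimum. A complete noncompact surface that carries a nonconstant function with pure-trace Hessian and a critical point is diffeomorphic to $\mathbb R^2$ [Ta]. Hence neither the cylinder nor the Möbius band carries an AC expander.
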